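# The saddle-shaped solution of the fractional Allen–Cahn equation is a minimizer, and the fractional De Giorgi conjecture fails in dimension nine

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma\in(0,1)$ and every $m\ge4$, we prove that the saddle-shaped solution of $(-\Delta)^\gamma u=u-u^3$ in $\mathbb R^{2m}$ is a global minimizer. In every bounded domain it is the only solution with its exterior values. We deduce that, for every $\gamma\in(0,1)$ and $N\ge9$, the equation has bounded monotone solutions in $\mathbb R^N$ that are not one-dimensional. The results hold for every unbounded Bernstein function of the Laplacian and every odd bistable nonlinearity that is concave on $[0,1]$. The main tool is a commutator inequality between the heat semigroup and an explicit divergence-free vector field.

## 1. Introduction

For $x=(x',x'')\in\mathbb R^m\times\mathbb R^m$, write
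$$s=|x'|,\qquad t=|x''|,\qquad r=|x|,\qquad x^\star=(x'',x'),\qquad \mathcal O=\{s>t\}.$$
The Simons cone is $\partial\mathcal O$. A function on $\mathbb R^{2m}$ is *doubly radial* if it depends only on $s$ and $t$. We call it *odd* if in addition $v(x^\star)=-v(x)$, and *even* if in addition $v(x^\star)=v(x)$. A *saddle-shaped solution* is an odd solution that is positive in $\mathcal O$.

Felipe-Navarro and Sanz-Perela [12, 13] proved existence and uniqueness of saddle-shaped solutions for a class of integro-differential Allen–Cahn equations. They single out as a main open problem whether these solutions minimize the energy in dimensions $2m\ge8$. Their motivation is to disprove, in high dimensions, the nonlocal version of De Giorgi's conjecture, which asks whether bounded solutions that are monotone in one direction are one-dimensional. We settle both questions for the fractional Laplacian and a large class of other operators.

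### Previous results

*The Laplacian.* Cabré [3] proved that the saddle solution is stable for $2m\ge14$, and Liu, Wang and Wei [18] treated $2m=8,10,12$. Non-planar minimizers in dimension eight were constructed in [17]. Recently, Lee and Sarnataro [16] proved that the saddle solution of $-\Delta u=u-u^3$ is a minimizer for $2m\ge8$. The counterexample to De Giorgi's conjecture in dimension nine is due to del Pino, Kowalczyk and Wei [7].

*The fractional perimeter.* Novaga and Paolini [19] proved that the Simons cone in $\mathbb R^8$ is minimizing for orders close to one. Del Pino and Wei [8] proved this for all orders and constructed non-flat entire minimal graphs over $\mathbb R^8$.

*The fractional Allen–Cahn equation.* The saddle solution is unstable for $2m\le6$ (Cinti [5]) and stable for $2m\ge14$ [11]. Minimizers are one-dimensional in dimensions $N\le7$ when $\gamma\ge1/2$ (Savin [20]) and when $\gamma$ is slightly below $1/2$ [10].

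To my knowledge, stability of the saddle solution was open in dimensions $8,10,12$, and its minimality was not known in any dimension. A counterexample to the fractional De Giorgi conjecture was announced for $\gamma>1/2$ in connection with [4]; the later paper [9] records that none is available in the literature. I know of no such result or announcement for $\gamma\le1/2$.

### Setting

Let $\psi$ be an **unbounded Bernstein function** with $\psi(0)=0$:
$$\psi(\lambda)=\kappa\lambda+\int_0^\infty(1-e^{-\lambda\tau})\,\Pi(d\tau),\qquad \kappa\ge0,\quad \Pi\ge 0,\quad\int\min(1,\tau)\,\Pi(d\tau)<\infty .$$
Let $P_\tau=e^{\tau\Delta}$ be the heat semigroup on $\mathbb R^N$, with kernel $H_\tau$. The operator $L=\psi(-\Delta)$ is
$$Lv(x)=-\kappa\Delta v(x)+\mathrm{P.V.}\!\int\big(v(x)-v(\bar x)\big)K(x-\bar x)\,d\bar x,\qquad K=\int H_\tau\,\Pi(d\tau).$$
These kernels $K$ are exactly the completely monotone functions of $|x|^2$ with $\int\min(1,|x|^2)K<\infty$. Unboundedness of $\psi$ means that $\kappa>0$ or $K\notin L^1$. Examples are $(-\Delta)^\gamma$ for $0<\gamma\le1$, sums of such powers, $(1-\Delta)^\gamma-1$, and $\log(1-\Delta)$.

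We assume that
$$f\in C^1([-1,1])\text{ is odd and concave on }[0,1],\qquad f(1)=0,\qquad f>0\text{ on }(0,1).$$
Thus $f'(0)>0>f'(1)$. Let $W'=-f$ with $W(\pm1)=0$. The energy is
$$E(v;\Omega)=\frac\kappa2\int_\Omega|\nabla v|^2+\frac14\iint_{(\mathbb R^N)^2\setminus(\Omega^c)^2}|v(x)-v(\bar x)|^2K(x-\bar x)\,dx\,d\bar x+\int_\Omega W(v).$$

Solutions and competitors take values in $[-1,1]$. By truncation, this is no restriction on competitors when $W$ is extended as a nonnegative function. Equations and differential inequalities are understood in distributions. This makes sense for bounded functions because $L\varphi\in L^1$ for $\varphi\in C_c^\infty$.

Lemma 2 below shows that $Lu=f(u)$ has a largest saddle-shaped solution, in the sense of the order on $\mathcal O$. We call it *the saddle solution*. Under the hypotheses of [13] it is the only saddle-shaped solution. This covers $(-\Delta)^\gamma u=u-u^3$.

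### New results

**Theorem A.** *Let $m\ge4$, and let $u$ be the saddle solution of $Lu=f(u)$ in $\mathbb R^{2m}$.*

1. *The solution $u$ is a strict global minimizer: $E(u;B_R)<E(v;B_R)$ whenever $v-u$ has compact support in $B_R$ and is not zero almost everywhere. In particular, $u$ is stable.*
2. *Let $\Omega$ be bounded and open. If $v:\mathbb R^{2m}\to[-1,1]$ is continuous, $Lv\le f(v)$ in $\Omega$, and $v\le u$ outside $\Omega$, then $v\le u$ everywhere. The same holds with the inequalities reversed.*

Together with [5], this shows that the saddle solution of $(-\Delta)^\gamma u=u-u^3$ is a minimizer exactly when $2m\ge8$. It also shows that the dimension in the classifications of minimizers in [10, 20] is sharp.

**Theorem B.** *For every $N\ge9$, the equation $LU=f(U)$ has a continuum of continuous solutions $U:\mathbb R^N\to(-1,1)$ that are strictly increasing in $x_N$ and are not one-dimensional. For $(-\Delta)^\gamma U=U-U^3$, with any $\gamma\in(0,1)$, these solutions are smooth and satisfy $\partial_{x_N}U>0$.*

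**Corollary C.** *Let $m\ge4$, $\kappa=0$ and $\int\min(1,|x|)K<\infty$. Then $\mathcal O$ minimizes in every ball the nonlocal perimeter*
$$\operatorname{Per}_K(F;B_R)=\frac12\iint_{(\mathbb R^{2m})^2\setminus(B_R^c)^2}|\mathbf 1_F(x)-\mathbf 1_F(\bar x)|\,K(x-\bar x)\,dx\,d\bar x .$$

For $m=4$ and fractional kernels, Corollary C recovers the minimality of the cone proved in [8].

Two questions are not settled here. We do not treat kernels that are only convex in $|x|^2$, which are allowed in [13]. We also do not prove that the solutions in Theorem B tend to $\pm1$ as $x_N\to\pm\infty$, an extra hypothesis that is sometimes added to De Giorgi's conjecture.

### Method

We penalize the equation outside a ball and split its largest solution into odd and even parts. These parts have opposite monotonicity in $\mathcal O$. This splitting and sign pattern appear, for the Laplacian, in Lee and Sarnataro [16]. They combine it with the local stress–energy tensor and sharp asymptotics of the minimizers from [17].

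Our proof needs no asymptotic analysis. It rests on the divergence-free field
$$X=\frac{(s^2x',\,-t^2x'')}{r^{m+2}},$$
which is parallel to the gradient of the quartic $s^4-t^4$ used by De Philippis and Paolini [6]. For $m\ge4$, the commutator of $X$ with the heat semigroup has a sign on pairs of functions with this monotonicity. A Pohozaev identity gives the opposite sign, so the even part vanishes.

Theorem B follows the strategy of Jerison and Monneau [15], implemented by a fixed-point argument and the sliding method as in [2].

## 2. The resolvent and two invariant cones

Set
$$M=8\max|f'|,\qquad G(v)=v+f(v)/M .$$
Then $G$ is odd and $G(1)=1$. Its derivative is even and nonincreasing on $[0,1]$, and
$$\tfrac78\le G'\le\tfrac98,\qquad G'(0)>1>G'(1).$$

The function $M/(M+\psi)$ is completely monotone, being the composition of a completely monotone function with a Bernstein function. It equals $1$ at zero and vanishes at infinity. By Bernstein's theorem it is the Laplace transform of a probability measure $\varrho$ on $(0,\infty)$; see [1, Chapters 1 and 3]. Hence
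$$Q:=M(M+L)^{-1}=\int_0^\infty P_\tau\,\varrho(d\tau).$$

Thus $Q$ is convolution with a positive, radially decreasing function of integral one. It maps bounded subsets of $L^\infty$ to equicontinuous families and commutes with bounded pointwise limits. On functions of fewer variables it acts as the corresponding lower-dimensional operator.

For test functions we have $Q(L+M)\varphi=M\varphi$. Convolving with $\varphi$ shows that, for bounded $v$ and $g$, the equation $(L+M)v=Mg$ in the whole space is equivalent to $v=Qg$. In particular,
$$Lv=f(v)\text{ in }\mathbb R^N\quad\Longleftrightarrow\quad v=QG(v).$$

In $\mathbb R^{2m}$ we use the coordinates
$$y=\frac{s+t}{\sqrt2},\qquad z=\frac{s-t}{\sqrt2}.$$
Then $r^2=y^2+z^2$ and $\mathcal O=\{0<z\le y\}$, and $\star$ changes the sign of $z$. Define
$$\begin{aligned}
\mathcal A&=\{\phi\in L^\infty\cap W^{1,1}_{\rm loc}:\ \phi\text{ odd},\quad \phi\ge0,\ \phi_y\ge0,\ \phi_z\ge0\text{ a.e. in }\mathcal O\},\\
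\mathcal B&=\{\phi\in L^\infty\cap W^{1,1}_{\rm loc}:\ \phi\text{ even},\quad \phi\ge0,\ \phi_y\le0,\ \phi_z\le0\text{ a.e. in }\mathcal O\}.
\end{aligned}$$

Every $\phi\in\mathcal A\cup\mathcal B$ satisfies
$$\int_{B_\rho}r^{1-m}|\nabla\phi|\,dx\le C_m\,\rho^m\|\phi\|_\infty\qquad(\rho>0).\tag{1}$$
Indeed, the volume element is $c_m(y^2-z^2)^{m-1}dy\,dz$, and $r^{1-m}(y^2-z^2)^{m-1}\le\rho^{m-1}$ in $B_\rho$. Monotonicity along coordinate lines gives
$$\iint_{0<z<y<\rho}(|\phi_y|+|\phi_z|)\,dy\,dz\le2\rho\|\phi\|_\infty .$$

**Lemma 1.**

(a) *If $\phi$ is bounded, odd and nonnegative in $\mathcal O$, then so are $P_\tau\phi$ and $Q\phi$. They are positive in $\mathcal O$ unless $\phi=0$ a.e.*

(b) *$P_\tau$ preserves $\mathcal A$ and $\mathcal B$. If $\phi\in\mathcal A\cup\mathcal B$ is nonconstant, then $(P_\tau\phi)_y$ and $(P_\tau\phi)_z$ do not vanish in $\{0<z<y\}$.*

(c) *If $\phi$ is the pointwise limit of a uniformly bounded sequence in $\mathcal A$, then $Q\phi\in\mathcal A$ and $\nabla Q\phi=\int\nabla P_\tau\phi\,\varrho(d\tau)$. The same holds for $\mathcal B$.*

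*Proof.* Let
$$e_s=(x'/s,0),\qquad e_t=(0,x''/t),\qquad e_y=\frac{e_s+e_t}{\sqrt2},\qquad e_z=\frac{e_s-e_t}{\sqrt2}.$$
Where $s$ or $t$ vanishes, choose any unit vector in the corresponding factor. Then $x=ye_y+ze_z$ and $\nabla\phi=\phi_ye_y+\phi_ze_z$.

For a second point $\bar x$, put
$$\alpha=\tfrac12(e_s\cdot\bar e_s+e_t\cdot\bar e_t),\qquad\beta=\tfrac12(e_s\cdot\bar e_s-e_t\cdot\bar e_t).$$
Then $e_y\cdot\bar e_y=e_z\cdot\bar e_z=\alpha$ and $e_y\cdot\bar e_z=e_z\cdot\bar e_y=\beta$. Consequently
$$\frac{x\cdot\bar x}{2\tau}=\mu\alpha+\nu\beta,\qquad\mu=\frac{y\bar y+z\bar z}{2\tau},\qquad\nu=\frac{y\bar z+z\bar y}{2\tau}.$$

Let $\mathbb E$ denote the average over the two angular variables of $\bar x$. The quantities $e_s\cdot\bar e_s$ and $e_t\cdot\bar e_t$ are independent, symmetric and identically distributed. So the law of $(\alpha,\beta)$ is invariant under a change of sign of either coordinate. As in Ginibre's proof of correlation inequalities [14], it follows that
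$$F(\mu,\nu):=\mathbb E\,e^{\mu\alpha+\nu\beta}=\sum_{i,j\ge0}\frac{\mathbb E[\alpha^{2i}\beta^{2j}]}{(2i)!\,(2j)!}\,\mu^{2i}\nu^{2j}.$$
Thus $F$, $F_\mu$ and $F_\nu$ are nonconstant power series with nonnegative coefficients.

Put $\omega=(4\pi\tau)^{-m}e^{-(|x|^2+|\bar x|^2)/4\tau}$. For bounded doubly radial $\phi$,
$$P_\tau\phi(x)=\int\omega\,F\,\phi(\bar x)\,d\bar x .$$
For $\phi\in\mathcal A\cup\mathcal B$, estimate (1) justifies $\nabla P_\tau\phi=P_\tau\nabla\phi$. This gives
$$(P_\tau\phi)_y=\int\omega\,(F_\mu\phi_y+F_\nu\phi_z)\,d\bar x,\qquad(P_\tau\phi)_z=\int\omega\,(F_\nu\phi_y+F_\mu\phi_z)\,d\bar x .$$

Each of $\phi,\phi_y,\phi_z$ is even or odd in $\bar z$. We may therefore integrate over $\mathcal O$ only, replacing each $\Psi\in\{F,F_\mu,F_\nu\}$ by
$$\Psi(\mu,\nu)\pm\Psi(\mu^\star,\nu^\star),\qquad\mu^\star=\frac{y\bar y-z\bar z}{2\tau},\qquad\nu^\star=\frac{z\bar y-y\bar z}{2\tau}.$$
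For $x,\bar x\in\mathcal O$ we have $|\mu^\star|<\mu$ and $|\nu^\star|<\nu$. Hence all these kernels are strictly positive. This proves (a) and (b).

For (c), let $\phi_k\to\phi$ be the given sequence. The functions $P_\tau\phi_k$ and their gradients converge pointwise, so $P_\tau\phi$ lies in the same cone. By (1), $\nabla P_\tau\phi$ is bounded in $L^1_{\rm loc}$ uniformly in $\tau$. Fubini's theorem completes the proof. ∎

**Lemma 2.** *There is a continuous solution $u=QG(u)$ in $\mathcal A$ with $0<u<1$ in $\mathcal O$. Every odd function $\phi$ with $|\phi|\le1$ and $\phi\le QG(\phi)$ in $\mathcal O$ satisfies $\phi\le u$ in $\mathcal O$. In particular, $u$ is the largest saddle-shaped solution.*

*Proof.* Set $u^{(0)}=\operatorname{sign}z$ and $u^{(k+1)}=QG(u^{(k)})$. By Lemma 1(a), this sequence is nonnegative and nonincreasing in $\mathcal O$. It stays above every $\phi$ as in the statement. Its limit $u$ satisfies $u=QG(u)$.

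The function $G(u^{(0)})=u^{(0)}$ is the limit of $\tanh(jyz)\in\mathcal A$ as $j\to\infty$. Also, $G$ preserves the $[-1,1]$-valued elements of $\mathcal A$. Lemma 1(c) gives $u^{(k)}\in\mathcal A$ for $k\ge1$, and then $u\in\mathcal A$.

To see that $u\ne0$, take $\phi=\eta(s^2-t^2)e^{-\epsilon r^2}$. Since $s^2-t^2$ is a harmonic polynomial of degree two,
$$P_\tau\phi=\eta(1+4\epsilon\tau)^{-m-2}(s^2-t^2)\,e^{-\epsilon r^2/(1+4\epsilon\tau)}.$$
So $Q\phi\ge c_\epsilon\phi$ in $\mathcal O$, where $c_\epsilon=\int(1+4\epsilon\tau)^{-m-2}\varrho(d\tau)$ tends to $1$ as $\epsilon\to0$. Fix $\epsilon$ with $c_\epsilon G'(0)>1$. For small $\eta>0$ we have $c_\epsilon G(\phi)\ge\phi$ in $\mathcal O$, and therefore $QG(\phi)\ge\phi$ there. Hence $u\ge\phi>0$ in $\mathcal O$. Positivity of the kernel of $Q$ gives $|u|<1$. ∎

The same iteration works on $\mathbb R$, starting from $\operatorname{sign}\xi$ and using the lower barrier $\eta\xi e^{-\epsilon\xi^2}$ on $\{\xi>0\}$. It produces a nonzero nondecreasing function
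$$\ell=QG(\ell),\qquad\ell(-\xi)=-\ell(\xi).$$
Positivity of the kernel makes $\ell$ strictly increasing. Its limits are nonzero fixed points of $G$, so $\ell(\pm\infty)=\pm1$.

## 3. The commutator inequality

From now on $m\ge4$. We identify vector fields with first-order operators and set
$$Y=(s^2x',-t^2x''),\qquad X=r^{-m-2}Y,\qquad\Lambda=x\cdot\nabla .$$
On doubly radial functions,
$$\Lambda=y\partial_y+z\partial_z,\qquad Y=s^3\partial_s-t^3\partial_t=\frac{s^3-t^3}{\sqrt2}\,\partial_y+\frac{s^3+t^3}{\sqrt2}\,\partial_z .$$
The coefficients of $\partial_y$ and $\partial_z$ are positive in $\mathcal O$. Thus
$$\Lambda p,\ Yp\ge0\quad\text{and}\quad\Lambda q,\ Yq\le0\quad\text{in }\mathcal O\qquad(p\in\mathcal A,\ q\in\mathcal B).\tag{2}$$
The operator $\Lambda$ preserves parity, while $X$ and $Y$ reverse it.

We have $\operatorname{div}Y=(m+2)(s^2-t^2)$ and $Y\cdot x=r^2(s^2-t^2)$. Hence $\operatorname{div}X=0$. Moreover,
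$$|X|\le r^{1-m},\qquad|DX|\le Cr^{-m}.$$
So $X\in W^{1,1}_{\rm loc}(\mathbb R^{2m})$, and both $X$ and $DX$ belong to $L^1+L^\infty$.

**Lemma 3.** *For smooth doubly radial $p$ and $q$, let*
$$S(p,q)=\sum_{i,j}(\partial_iX^j+\partial_jX^i)\,\partial_ip\,\partial_jq .$$
*Then, away from the origin,*
$$S(p,q)=-r^{-m-4}\Big[6(s^2-t^2)\,\Lambda p\,\Lambda q+(m-4)\big(\Lambda p\,Yq+Yp\,\Lambda q\big)\Big].\tag{3}$$

*Proof.* The plane spanned by $e_s,e_t$ contains $x$ and $\nabla p$. On this plane $X=r^{-m-2}(s^3,-t^3)$. Therefore
$$\begin{aligned}
\tfrac12S(p,p)&=3r^{-m-2}(s^2p_s^2-t^2p_t^2)-(m+2)r^{-m-4}\Lambda p\,Yp\\
&=r^{-m-4}\Lambda p\,\big[3r^2(sp_s-tp_t)-(m+2)Yp\big].
\end{aligned}$$
Since $r^2(sp_s-tp_t)=2Yp-(s^2-t^2)\Lambda p$, this equals
$$-r^{-m-4}\Lambda p\,\big[3(s^2-t^2)\Lambda p+(m-4)Yp\big].$$
Polarization gives (3). ∎

The sign of $m-4$ in (3) is the only reason for the restriction on the dimension.

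**Proposition 4.** *Let $a\in\mathcal A$ and $b\in\mathcal B\cap L^1$ both be nonzero. Then, for every $\tau>0$,*
$$\int\big(b\,XP_\tau a+a\,XP_\tau b\big)\,dx>0.\tag{4}$$
*If also $b\le C(1+r)^{-2m}$, then $b\,XQa$ and $a\,XQb$ are integrable, and*
$$\int\big(b\,XQa+a\,XQb\big)\,dx>0.\tag{5}$$

*Proof.* For $0<\sigma<\tau$, put $p=P_\sigma a$ and $q=P_{\tau-\sigma}b$. Define
$$I(\sigma)=\int q\,Xp=-\int p\,Xq .$$
The function $p$ and all its derivatives are bounded. The function $q$ and all its derivatives lie in $L^1\cap L^\infty$. These bounds are locally uniform in $\sigma$. Together with the bounds on $X$, they justify differentiation and integration by parts. Using $\operatorname{div}X=0$, we find
$$\begin{aligned}
I'(\sigma)&=\int\big(q\,X\Delta p-\Delta q\,Xp\big)=-\int\big(\Delta p\,Xq+\Delta q\,Xp\big)\\
&=\int\big(S(p,q)+X(\nabla p\cdot\nabla q)\big)=\int S(p,q).
\end{aligned}$$

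By (3), $S(p,q)$ is even. Both $a$ and $b$ are nonconstant, so Lemma 1(b) gives $\Lambda p>0>\Lambda q$ in $\{0<z<y\}$. Now (2) and (3) show that $S(p,q)>0$ almost everywhere. Thus $I$ is strictly increasing. Its endpoint limits are
$$I(\tau-)=\int b\,XP_\tau a,\qquad I(0+)=-\int a\,XP_\tau b .$$
This proves (4).

By (2) and parity, $b\,XP_\tau a\ge0\ge a\,XP_\tau b$ almost everywhere. Suppose that $b\le C(1+r)^{-2m}$. Using (4), and then (1) on dyadic annuli, we obtain
$$\int|a\,XP_\tau b|\le\int b\,XP_\tau a\le C\sum_{j\ge0}2^{-2mj}\,2^{mj},$$
with $C$ independent of $\tau$. By Lemma 1(c) and Fubini's theorem, we may integrate (4) against $\varrho(d\tau)$. This gives (5). ∎

## 4. Uniqueness for a penalized equation

Fix $R>0$. Choose a smooth, radial, radially nondecreasing function $\theta$ on $\mathbb R^{2m}$ such that
$$\theta=0\text{ in }B_R,\qquad\theta=\tfrac14\text{ outside }B_{R+1}.$$
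For measurable $v$ with $|v|\le1$, define
$$\mathcal N(v)=G(v)-\theta\,(v-u),\qquad Tv=Q\mathcal N(v).$$
Since $G'-\theta\ge5/8$, both maps preserve order. Since $\mathcal N(1)\le1$ and $\mathcal N(-1)\ge-1$, they preserve the bound $|v|\le1$. Also $Tu=u$.

**Proposition 5.** *As $k\to\infty$, $T^k(1)\downarrow u$ and $T^k(-1)\uparrow u$ pointwise. Hence $T^kv\to u$ for every measurable $v$ with $|v|\le1$.*

*Proof.* The map $v(x)\mapsto-v(x^\star)$ commutes with $T$ and fixes $u$. It therefore suffices to treat $T^k(1)$.

**Step 1: an invariant class.** Let $\mathcal S$ be the set of functions $v=w+d$ with
$$|v|\le1,\qquad w\in\mathcal A,\qquad d\in\mathcal B,\qquad w\le u\text{ in }\mathcal O .$$
It contains the constant $1$. If $v\in\mathcal S$, then $|w\pm d|\le1$. The odd and even parts of $\mathcal N(v)$ are
$$\begin{aligned}
a&=\tfrac12\big[G(w+d)+G(w-d)\big]+\theta(u-w),\\
b&=\tfrac12\big[G(w+d)-G(w-d)\big]-\theta d .
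\end{aligned}$$
The oddness of $G$ and the bounds on $G'$ give, in $\mathcal O$,
$$a\ge\theta u,\qquad0\le b\le(\tfrac98-\theta)\,d .\tag{6}$$

Put $g_\pm=\frac12[G'(w-d)\pm G'(w+d)]$. Then $g_+>\theta$. In $\mathcal O$ we have $|w-d|\le w+d$, so $g_-\ge0$ there. For $\partial=\partial_y$ or $\partial_z$ we also have $\partial\theta\ge0$ in $\mathcal O$. Therefore, in $\mathcal O$,
$$\begin{aligned}
\partial a&=(g_+-\theta)\,\partial w-g_-\,\partial d+\theta\,\partial u+(u-w)\,\partial\theta\ \ge0,\\
\partial b&=(g_+-\theta)\,\partial d-g_-\,\partial w-d\,\partial\theta\ \le0 .
\end{aligned}$$
So $a\in\mathcal A$ and $b\in\mathcal B$.

For fixed $w\ge0$, the expression $\frac12[G(w+d)+G(w-d)]$ is nonincreasing in $d\ge0$, since its derivative is $-g_-$. Hence, in $\mathcal O$,
$$a\le G(w)+\theta(u-w)\le G(u).$$
Lemma 1 now gives $Qa\in\mathcal A$, $Qb\in\mathcal B$, and $Qa\le u$ in $\mathcal O$. Thus $T\mathcal S\subset\mathcal S$.

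**Step 2: the limit and the decay of its even part.** The sequence $T^k(1)$ decreases to a continuous fixed point $v\ge u$ of $T$. Write $v=w+d$ and $\mathcal N(v)=a+b$ for the decompositions into odd and even parts. Then
$$w=Qa,\qquad d=Qb .$$
By Step 1, $a$ and $b$ are bounded pointwise limits of elements of $\mathcal A$ and $\mathcal B$. Lemma 1(c) gives $v\in\mathcal S$. Step 1 then gives $a\in\mathcal A$, $b\in\mathcal B$ and (6).

From (6) and $b\le1$ we get $b\le\frac78Qb+\mathbf 1_{B_{R+1}}$. Iterating this inequality,
$$b\le\bar b:=\sum_{j\ge0}\big(\tfrac78\big)^jQ^j\mathbf 1_{B_{R+1}},\qquad d\le Q\bar b .$$
Both $\bar b$ and $Q\bar b$ are bounded, integrable, radial and radially nonincreasing. Consequently
$$b\in L^1,\qquad b+d\le C(1+r)^{-2m}.\tag{7}$$

**Step 3: a Pohozaev identity.** By (1), $Xw$ and $Xd$ are integrable on every ball $B_\rho$. Odd functions integrate to zero on $B_\rho$, and $X$ reverses parity. Hence
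$$\begin{aligned}
\int_{B_\rho}(b\,Xw+a\,Xd)&=\int_{B_\rho}\mathcal N(v)\,Xv\\
&=\int_{B_\rho}G(v)\,Xv-\int_{B_\rho}\theta\,\big[d\,Xw+(w-u)\,Xd\big].
\end{aligned}\tag{8}$$
The last integrand is even. It is nonnegative by (2) and the inequality $w\le u$ in $\mathcal O$.

Let $\Gamma$ be a primitive of $G$, so that $\Gamma(-\sigma)=\Gamma(\sigma)$. The function $\Gamma(v)$ is continuous and belongs to $W^{1,1}_{\rm loc}$. Apply the divergence theorem on $B_\rho\setminus B_\epsilon$. The inner boundary term is $O(\epsilon^m)$, so
$$\int_{B_\rho}G(v)\,Xv=\int_{\partial B_\rho}\Gamma(v)\,\frac{X\cdot x}{\rho}.$$
Since $X\cdot x$ is odd, only the odd part of $\Gamma(v)$ contributes. That part is $\frac12[\Gamma(w+d)-\Gamma(w-d)]$, whose absolute value is at most $d$. By (7), the boundary integral is
$$O\big(\rho^{2m-1}\rho^{1-m}\rho^{-2m}\big)=O(\rho^{-m}).$$

By (6), $a\ne0$. Suppose that $b\ne0$. Then Proposition 4 applies, and letting $\rho\to\infty$ in (8) gives
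$$\int(b\,XQa+a\,XQb)\le0 .$$
This contradicts (5). So $b=0$, and therefore $d=0$. Now $v-u$ is odd and nonnegative on all of $\mathbb R^{2m}$. Hence $v=u$. ∎

## 5. Minimality

### Proof of Theorem A(1)

We first check that $u$ has locally finite energy. Its mollifications $u_\epsilon$ satisfy $|Lu_\epsilon|\le\max|f|$ and
$$2\kappa|\nabla u_\epsilon(x)|^2+\int|u_\epsilon(x)-u_\epsilon(\bar x)|^2K(x-\bar x)\,d\bar x=2u_\epsilon Lu_\epsilon-L(u_\epsilon^2).$$
Integrate against a nonnegative $\chi\in C_c^\infty$. The result is at most $2\max|f|\,\|\chi\|_1+\|L\chi\|_1$. Lower semicontinuity gives $E(u;B_R)<\infty$.

Let $v=u+\zeta$ be a competitor of finite energy. With the unitary Fourier transform,
$$\mathcal D(\zeta):=\int\psi(|\omega|^2)|\hat\zeta(\omega)|^2\,d\omega=\kappa\int|\nabla\zeta|^2+\frac12\iint|\zeta(x)-\zeta(\bar x)|^2K(x-\bar x)\,dx\,d\bar x<\infty .$$
Mollifications of $\zeta$ converge with respect to $\mathcal D$ and in $L^2$. So $\zeta$ is an admissible test function in $Lu=f(u)$. Expanding the energy gives
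$$E(v;B_R)-E(u;B_R)=\tfrac12\mathcal D(\zeta)+\int\big[W(u+\zeta)-W(u)+f(u)\zeta\big].\tag{9}$$

Let $\mathcal H$ be the Hilbert space with norm $\|\eta\|^2=\|\eta\|_{L^2}^2+\mathcal D(\eta)/M$. For $g\in L^2$ we have $Qg\in\mathcal H$ and $\langle Qg,\eta\rangle_{\mathcal H}=\int g\eta$. For $\eta\in\mathcal H$ with $|u+\eta|\le1$, define
$$J(\eta)=\tfrac12\|\eta\|^2-\int\Phi(x,\eta(x))\,dx,\qquad\Phi(x,\eta)=\int_0^\eta\big[G(u+\sigma)-G(u)-\theta\sigma\big]\,d\sigma .$$
Since $\theta\zeta=0$, the right side of (9) equals $MJ(\zeta)$.

The function $\Phi$ is convex in $\eta$ and satisfies $0\le\Phi\le\frac12(\frac98-\theta)\eta^2$. Hence
$$J(\eta)\ge-\frac1{16}\int_{B_{R+1}}\eta^2 .\tag{10}$$

Put $\zeta_k=T^kv-u$. Then $\zeta_0=\zeta$ and $\zeta_{k+1}=Q[\Phi_\eta(\cdot,\zeta_k)]\in\mathcal H$. By convexity,
$$\int\Phi(\cdot,\zeta_{k+1})\ge\int\Phi(\cdot,\zeta_k)+\langle\zeta_{k+1},\zeta_{k+1}-\zeta_k\rangle_{\mathcal H}.$$
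It follows that
$$J(\zeta_{k+1})\le J(\zeta_k)-\tfrac12\|\zeta_{k+1}-\zeta_k\|^2 .$$

By Proposition 5, $\zeta_k\to0$ pointwise and boundedly. So (10) gives $\liminf J(\zeta_k)\ge0$, and therefore
$$J(\zeta)\ge\frac12\sum_{k\ge0}\|\zeta_{k+1}-\zeta_k\|^2 .$$
If the sum vanishes, then $\zeta=\zeta_k$ for every $k$, so $\zeta=0$. This proves strict minimality.

Since $|u|<1$, we may take $\zeta=\epsilon\varphi$ with $\varphi\in C_c^\infty$ and let $\epsilon\to0$ in (9). This gives stability: $\mathcal D(\varphi)\ge\int f'(u)\varphi^2$. ∎

### Proof of Theorem A(2)

Choose $R$ with $\Omega\subset B_R$, and put $v_k=T^k(1)\ge u$. We show by induction that $v\le v_k$. This is clear for $k=0$. If it holds for $k$, the continuous function $h=v-v_{k+1}$ satisfies
$$(L+M)h\le M\big(G(v)-G(v_k)\big)\le0\text{ in }\Omega,\qquad h\le0\text{ outside }\Omega .$$

Suppose that $h$ is positive somewhere. For small $\epsilon$, its mollification $h_\epsilon$ attains a positive global maximum at a point whose distance from $\Omega^c$ exceeds $\epsilon$. At that point $(L+M)h_\epsilon>0$, a contradiction. Hence $v\le v_{k+1}$.

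Proposition 5 now gives $v\le u$. For supersolutions, apply this result to $-v(x^\star)$. ∎

### Proof of Corollary C

Let $u_j$ be the saddle solution for the nonlinearity $jf$. With $Q$ and $G$ built from $(j+1)f$, Lemma 1(a) gives $u_j\le QG(u_j)$ in $\mathcal O$. By Lemma 2, $u_j\le u_{j+1}$ there. So $u_j$ converges to an odd function that is positive in $\mathcal O$. Since $f(u_j)=Lu_j/j\to0$ in distributions, this limit equals $\operatorname{sign}z$ almost everywhere.

Let $F$ agree with $\mathcal O$ outside $B_R$. Define $v_j=2\cdot\mathbf 1_F-1$ in $B_R$ and $v_j=u_j$ outside. Let $E_j$ be the energy with potential $jW$. Theorem A in a larger ball, after cancelling the common terms, gives
$$E_j(u_j;B_R)\le E_j(v_j;B_R).$$

By Fatou's lemma and $W\ge0$, the lower limit of the left side is at least $2\operatorname{Per}_K(\mathcal O;B_R)$. On the right, the potential term vanishes. Moreover, $\int_{B_R}\int_{B_R^c}K(x-\bar x)\,d\bar x\,dx<\infty$ by the hypothesis on $K$. By dominated convergence, the right side tends to $2\operatorname{Per}_K(F;B_R)$. ∎

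## 6. Monotone solutions that are not one-dimensional

We need two consequences of the sliding method. In the first, $\xi$ denotes one Cartesian coordinate of $\mathbb R^N$, and $\ell_c=\ell(\xi+c)$.

**Lemma 6.** *Let $V,\varphi:\mathbb R^N\to[-1,1]$ and $\vartheta:\mathbb R^N\to[0,\frac14]$ be continuous. Suppose that*
$$V=Q\big[G(V)-\vartheta(V-\varphi)\big],\qquad V\to1\text{ uniformly as }\xi\to+\infty .$$

(a) *Suppose that every point lies within a fixed distance of a unit ball on which $\vartheta=\frac14$. If $\varphi\ge\ell_{\bar c}$ for some $\bar c\in\mathbb R$, then $V\ge\ell_{\bar c}$.*

(b) *If $N=1$, $\vartheta=0$ and $V(0)=0$, then $V=\ell$.*

*Proof.* In case (b), take $\varphi=1$ and $\bar c=1$. Choose $\delta,q\in(0,1)$ such that $G'(\sigma)\le q$ for $1-\delta\le|\sigma|\le1$. Choose $A>0$ such that $V>1-\delta$ for $\xi>A$ and $\ell_{\bar c}<-1+\delta$ for $\xi<-A$.

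For $c\le\bar c$, the function $h=V-\ell_c$ satisfies
$$h=Q\big[gh+\vartheta(\varphi-\ell_c)\big],\qquad g=\int_0^1G'(\ell_c+\sigma h)\,d\sigma-\vartheta\ge\tfrac58 .\tag{11}$$
Let $S_c=\{\xi\le A,\ \ell_c\ge-1+\delta\}$. This set lies in $\{|\xi|\le A\}$ and is empty for very negative $c$.

If $h\ge0$ on $S_c$, then $h\ge0$ everywhere. Indeed, at any point where $h<0$, we then have either $1-\delta<V<\ell_c$ or $V<\ell_c<-1+\delta$. So $g\le q$ at such points. By (11), the negative part $h^-$ satisfies $\sup h^-\le q\sup h^-$, and hence vanishes.

Thus $c^*=\sup\{c\le\bar c:V\ge\ell_c\}$ is well defined, and $V\ge\ell_{c^*}$. By the preceding paragraph and the uniform continuity of $\ell$,
$$c^*<\bar c\quad\Longrightarrow\quad\inf_{|\xi|\le A}(V-\ell_{c^*})=0 .\tag{12}$$

In case (a), suppose that $c^*<\bar c$. Then (11) gives
$$V-\ell_{c^*}\ge Q\big[\vartheta(\ell_{\bar c}-\ell_{c^*})\big].$$
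The kernel of $Q$ is positive and radially decreasing, and $\ell$ is strictly increasing. By the hypothesis on $\vartheta$, the right side has a positive lower bound on $\{|\xi|\le A\}$. This contradicts (12).

In case (b), $V(0)=0$ forces $c^*\le0<\bar c$. By (12), the nonnegative function $h=V-\ell_{c^*}$ vanishes somewhere. Since $h\ge\frac58Qh$, it vanishes identically. Evaluating at zero gives $c^*=0$. ∎

We now write points of $\mathbb R^{2m+1}$ as $(x,\xi)$. The function $\theta=\theta(x)$ is the one from Section 4.

**Lemma 7.** *Let $U:\mathbb R^{2m+1}\to[-1,1]$ be nondecreasing in $\xi$ and satisfy*
$$U=Q\big[G(U)-\theta\,(U-\ell(\xi))\big].$$
*Then $U(x,\xi)\ge\ell(\xi)$.*

*Proof.* The function $h=1-U$ satisfies
$$h=Q\big[G(1)-G(U)-\theta h+\theta(1-\ell)\big]\le Q\big[\tfrac78h+\tfrac14h\,\mathbf 1_{\{|x|\le R+1\}}+1-\ell\big].\tag{13}$$

The limit $U^+(x)=\lim_{\xi\to+\infty}U(x,\xi)$ solves $U^+=Q[G(U^+)-\theta(U^+-1)]$ in $\mathbb R^{2m}$. Passing to the limit in (13) gives
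$$1-U^+\le Q\big[\tfrac78(1-U^+)+\mathbf 1_{B_{R+1}}\big].$$
So $\limsup_{|x|\to\infty}(1-U^+)$ is at most $\frac78$ times itself, and hence is zero. Apply Lemma 6(a) in $\mathbb R^{2m}$, with the coordinate $x_1$ and $\varphi=1$. It gives $U^+\ge\ell(x_1+\bar c)$ for every $\bar c$. Thus $U^+\equiv1$.

By Dini's theorem, $h\to0$ as $\xi\to+\infty$, uniformly for $|x|\le R+1$. By (13), $\lim_{\xi\to+\infty}\sup_xh(x,\xi)$ is at most $\frac78$ times itself, so it is zero. Lemma 6(a) in $\mathbb R^{2m+1}$, with $\bar c=0$, completes the proof. ∎

### Proof of Theorem B

Fix $m\ge4$ and $\varepsilon\in(0,\ell(1))$. We construct a monotone solution in $\mathbb R^{2m+1}$ with $U(0,0)=0$ and $U(0,1)=\varepsilon$.

Let $\mathcal K$ be the set of continuous functions $U:\mathbb R^{2m+1}\to[-1,1]$ that are doubly radial in $x$, nondecreasing in $\xi$, and satisfy
$$U(x^\star,-\xi)=-U(x,\xi).$$
It is a closed convex subset of $C(\mathbb R^{2m+1})$, with the topology of locally uniform convergence. Its elements vanish at the origin.

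For $\lambda\in[0,1]$, set
$$\varphi_\lambda(x,\xi)=(1-\lambda)u(x)+\lambda\ell(\xi),\qquad T_\lambda U=Q\big[G(U)-\theta\,(U-\varphi_\lambda)\big].$$
Since $\varphi_\lambda\in\mathcal K$ and $G'-\theta>0$, the map $T_\lambda$ preserves $\mathcal K$. Let $\pi$ be the nearest-point projection of $\mathbb R$ onto $[0,1]$. The map
$$(U,\lambda)\longmapsto\Big(T_\lambda U,\ \pi\big(\lambda+\varepsilon-U(0,1)\big)\Big)$$
is continuous from $\mathcal K\times[0,1]$ to itself. Its image is relatively compact by the Arzelà–Ascoli theorem. The Schauder–Tychonoff theorem provides a fixed point $(U_R,\lambda_R)$.

Neither endpoint value of $\lambda_R$ is possible:

- If $\lambda_R=0$, the fixed-point condition gives $U_R(0,1)\ge\varepsilon$. But $T_0$ preserves order and acts as $T$ on functions of $x$ alone. So $T^k(-1)\le U_R\le T^k(1)$ for all $k$. Proposition 5 gives $U_R(x,\xi)=u(x)$, and hence $U_R(0,1)=0$.
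- If $\lambda_R=1$, the fixed-point condition gives $U_R(0,1)\le\varepsilon$. But Lemma 7 gives $U_R(0,1)\ge\ell(1)>\varepsilon$.

Therefore $0<\lambda_R<1$, which forces $U_R(0,1)=\varepsilon$.

Each $U_R$ is the image under $Q$ of a function bounded by $1$, so the family is equicontinuous. Let $R\to\infty$ along a subsequence. Since $\theta=0$ for $|x|<R$, we obtain $U\in\mathcal K$ with
$$U=QG(U),\qquad U(0,0)=0,\qquad U(0,1)=\varepsilon .$$
Thus $LU=f(U)$, and $|U|<1$ by positivity of the kernel of $Q$.

For $c>0$, the function $G(U(x,\xi+c))-G(U(x,\xi))$ is nonnegative. It is not identically zero, since otherwise $U$ would be constant in $\xi$. Applying $Q$ shows that $U$ is strictly increasing in $\xi$.

Suppose that $U$ is one-dimensional. By strict monotonicity we may write $U(x,\xi)=V(e\cdot x+\xi)$, with $V$ strictly increasing and $e\in\mathbb R^{2m}$. Since $U(x,0)=U(-x,0)$, we have $e=0$. So $V=QG(V)$ on $\mathbb R$ and $V(0)=0$. The limit $V(+\infty)$ is a positive fixed point of $G$, so it equals $1$. Lemma 6(b) gives $V=\ell$, contradicting $V(1)=\varepsilon<\ell(1)$.

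Different values of $\varepsilon$ give different solutions. Taking $m=4$ proves the theorem for $N=9$. For $N>9$, add variables on which $U$ does not depend.

Finally, for $(-\Delta)^\gamma U=U-U^3$, standard regularity theory (see [13, Section 2.1]) shows that $U$ is smooth with bounded derivatives. Differentiating $U=QG(U)$ gives $U_\xi=Q[G'(U)U_\xi]>0$. ∎
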